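# The complexity of the intuitionistic modal cube and of intuitionistic conditional logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of all fifteen logics in the intuitionistic modal cube of Fischer Servi, Plotkin–Stirling and Simpson. The nine non-Euclidean logics, including IK, IK4 and IS4, are TOWER-complete. So are intuitionistic Gödel–Löb logic IGL and the conditional logic IntCK. These logics are therefore non-elementary but primitive recursive. The six Euclidean logics are EXPSPACE-complete. They include IS5, the one-variable fragment of intuitionistic predicate logic.

## 1. Introduction

Dalmonte and Girlando [3] give a nested calculus for Olkhovikov's intuitionistic conditional logic IntCK [14], and leave decision procedures and complexity bounds to future work. IntCK contains the basic intuitionistic modal logic IK, whose own complexity has remained open. We settle both questions, and the same question for the standard extensions of IK.

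**Previous results.**

- IK is decidable (Simpson [19]) and has the finite model property (Grefe [13]). Gao and Olivetti [10] record the conjecture that it is non-elementary, and state that its lower bound is open.
- Decidability of IK4 and IS4 was left open by Simpson. It was established by Girlando, Kuznets, Marin and Straßburger [11], correcting a 2023 paper with Morales. Piazza [15] and Fernández-Duque [5] gave other proofs for IK4. Decidability of IGL is also reported in [5]. According to [5], Kruskal's theorem occurs in all known proofs for IK4 and IS4 and "is likely to be required in some sense". I know of no earlier primitive recursive bound.
- IS5, also called MIPC, is the one-variable fragment of intuitionistic predicate logic [1]. The best upper bound I know is coN2EXPTIME, through the product logic S4×S5 [9].
- For all these logics, the best lower bound I know is PSPACE, inherited from intuitionistic propositional logic [20].

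Put tow(0) = 1 and tow(j+1) = 2^tow(j). The class TOWER consists of the problems solvable in time tow(e(n)) for some elementary function e. Completeness for TOWER is under elementary reductions, and TOWER-hard problems are not elementary [17].

**Theorem.**

1. IK, ID, IT, IKB, IDB, ITB, IK4, ID4, IS4, IGL and IntCK are TOWER-complete.
2. IK5, ID5, IK45, ID45, IKB5 and IS5 are EXPSPACE-complete under polynomial-time reductions.
3. Every set of formulas that contains IK and is contained in one of IS4, ITB and IGL is TOWER-hard. Every set between IK and IS5 is EXPSPACE-hard.
4. For each of the ten modal logics in (1), every non-theorem φ has a countermodel of the appropriate class with at most tow(e(|φ|)) points, where e is elementary.

By (1), the bound in (4) cannot be made elementary. Nor is there an elementary bound on proof size in any of the usual calculi for the logics in (1), including the nested calculus of [3].

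**Methods.** The lower bound uses programs on growing trees, similar to the Eden automata of Schubert, Urzyczyn and Walukiewicz-Chrząszcz [18], who obtain non-elementary hardness under a restriction on eigenvariables. We add a *jump* instruction, implemented by a form of Friedman's translation [8]. It lets us build nested counters in the style of Stockmeyer [21], as was done for classical product logics in [12].

For the transitive logics we construct countermodels whose modal chains cross only elementarily many clusters. We use maximal points in the sense of Fine [6], as does [5], and we duplicate clusters, as does [11]. No well-quasi-order is used.

## 2. Preliminaries

IK extends intuitionistic propositional logic by necessitation and the axioms

- □(A→B)→(□A→□B) and □(A→B)→(◇A→◇B),
- ¬◇⊥ and ◇(A∨B)→◇A∨◇B,
- (◇A→□B)→□(A→B).

A *model* (W, ≤, R, V) has a preorder ≤, a monotone valuation V and a relation R such that:

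- **(F1)** if x ≤ x′ and xRy, then x′Ry′ for some y′ ≥ y;
- **(F2)** if xRy and y ≤ y′, then x′Ry′ for some x′ ≥ x.

Write x ⊏ y if x′Ry for some x′ ≥ x. Then x ⊩ □A if y ⊩ A whenever x ⊏ y, and x ⊩ ◇A if y ⊩ A for some y with xRy. The other clauses are the intuitionistic ones. Forcing persists along ≤.

We use the standard completeness theorem [7, 16, 19 §3.3]. The extension of IK by any of the axioms D, T, B, 4, 5 is sound and complete for the models whose R is, correspondingly, serial, reflexive, symmetric, transitive, Euclidean. These extensions are the fifteen logics of the cube. Each has a canonical model in its class. Its points are the prime theories, ≤ is inclusion, and

xRy iff {A : □A ∈ x} ⊆ y and {◇A : A ∈ y} ⊆ x.

In this model, x ⊩ A iff A ∈ x. IGL is the logic of the transitive models with no infinite chain x₀ ⊏ x₁ ⊏ ⋯ [4].

Trees grow downwards, and maps into W are compared pointwise. We shall often use the following fact.

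**(TL)** Let h map a finite tree into W, with h(u) R h(v) whenever v is a child of u. If h(u) ≤ y, there is another such map h′ ≥ h with h′(u) = y.

To prove it, work outwards from u, using (F2) towards the root and (F1) elsewhere.

For the upper bounds, fix φ, let Σ be its set of subformulas, and put n = |Σ|. A *type* is a subset of Σ that omits ⊥, respects ∧ and ∨, and is closed under modus ponens. Put tp(x) = {A ∈ Σ : x ⊩ A}.

Suppose the elements a of a set with a relation R carry types λ(a) as labels. A *demand* at a is an implication or a □-formula in Σ∖λ(a). We say that A→B *fails locally* at a if A ∈ λ(a) and B ∉ λ(a). We say that □A *fails locally* at a if A ∉ λ(b) for some b with aRb.

**Lemma 1.** Let ≤ be a preorder on such a set that satisfies (F1) and (F2) and along which labels increase. Suppose that:

- **(Q1)** if aRb, then □A ∈ λ(a) implies A ∈ λ(b), and A ∈ λ(b) with ◇A ∈ Σ implies ◇A ∈ λ(a);
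- **(Q2)** if ◇A ∈ λ(a), then A ∈ λ(b) for some b with aRb;
- **(Q3)** every demand at a fails locally at some a′ ≥ a.

Then, with the valuation given by the labels, a ⊩ A iff A ∈ λ(a), for all A ∈ Σ.

*Proof.* Induction on A. For → and □, membership implies forcing by monotonicity of labels together with modus ponens or (Q1). The converse is (Q3). For ◇ use (Q1) and (Q2). ∎

## 3. Lower bounds

### 3.1 Programs

Fix d ≥ 1. A *store* S is a finite, nonempty, prefix-closed set of words over ℕ of length at most d. Its words are called *nodes*, and each carries a set of *marks* from a fixed finite alphabet. A node of length d−j has *height* j. We write S+a(u) for S with the mark a added at u.

A *program* has finitely many states, each with a *stratum* in {0,…,K}, and finitely many rules. For each k there are special marks src_k and tgt_k. Acceptance, written S ⊢ q(u), is the least relation closed under the following conditions.

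| Rule for q | Sufficient condition for S ⊢ q(u) |
|---|---|
| test a | u has the mark or height a |
| q₁ and q₂ | S ⊢ q₁(u) and S ⊢ q₂(u) |
| mark a; q′ | S+a(u) ⊢ q′(u) |
| up; q′ | S ⊢ q′(v), where v is the parent of u |
| down; q′ | S ⊢ q′(v) for some child v of u |
| new; q′ | S′ ⊢ q′(v), where S′ adds to S a new unmarked child v of u |
| jump p; q′ | for some node v, both S ⊢ q′(v) and S+src_k(u)+tgt_k(v) ⊢ p(v) |

The states q₁, q₂ and q′ have the same stratum as q. In a jump, k is the stratum of the *test* p, and k must be smaller than the stratum of q. The test sees the marked source and target. The continuation q′ runs without these two marks.

A state may have several rules, which gives existential choice. By induction, acceptance is preserved by injective maps of stores that preserve the root, parents and marks. In particular, it is preserved by adding nodes and marks.

The program *accepts* if S₀ ⊢ q₀(ε). Here S₀ consists of the unmarked root ε, and q₀ is an initial state of stratum K.

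### 3.2 From programs to formulas

We use as atoms the marks, the states, height symbols H₀,…,H_d, atoms e₋₁,…,e_K, and an atom J_r for each jump rule r. For a state q of stratum s put

q° = q ∨ e_{s−1}.

Each rule for q contributes the axioms e_s → α, with α as below and 0 ≤ j < d.

| Rule | α |
|---|---|
| test a | a → q° |
| q₁ and q₂ | q₁° ∧ q₂° → q° |
| mark a; q′ | (a → q′°) → q° |
| up; q′ | H_{j+1} ∧ q′° → □(H_j → q°) |
| down; q′ | H_{j+1} ∧ ◇(H_j ∧ q′°) → q° |
| new; q′ | H_{j+1} ∧ □(H_j → q′°) → q° |
| r = jump p; q′ | (e_k ∧ src_k → J_r) → q° |

Each jump rule also contributes

(∗) e_k ∧ q′ ∧ (tgt_k → p°) → J_r.

Note that (∗) contains the atom q′ itself, not q′°. Finally, for each atom z of the form e_i or J_r, add the *rigidity axioms* z→□z and ◇z→z. Let Γ be the conjunction of all the axioms, and put

Φ = (Γ ∧ □Γ ∧ ⋯ ∧ □^d Γ ∧ H_d ∧ e_K) → q₀°.

Its size is polynomial in d and in the size of the program.

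**Lemma 2.** If the program accepts, then Φ ∈ IK. Otherwise Φ belongs to none of IS4, ITB and IGL, and if d = 1 it does not belong to IS5.

*Proof.* **Suppose the program accepts.** Take any model. Call a map h from a store S to W *good* if:

- it sends parent–child pairs into R;
- each h(u) forces the marks and the height symbol of u;
- h(ε) forces □^i Γ for all i ≤ d.

Then every h(u) forces Γ. An atom e_i or J_r that is forced at one point of the image is forced at all of them. Applying (TL) to a good map gives a good map.

We prove by induction on acceptance that if S ⊢ q(u), q has stratum s, h is good and h(u) ⊩ e_s, then h(u) ⊩ q°. Applied to S₀, this shows that Φ is valid.

The rules test, and, up and down are immediate.

For mark, let y ≥ h(u) force a. By (TL) there is a good map for S+a(u) sending u to y, so y ⊩ q′°. Thus h(u) ⊩ a→q′°, and the axiom applies.

For new, let u have height j+1, and let h(u) ⊏ z ≤ z′ with z′ ⊩ H_j. By (F2) there is y ≥ h(u) with yRz′. Move u to y by (TL), and send the new child to z′. The induction hypothesis gives z′ ⊩ q′°, and the axiom applies.

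For jump, the induction hypothesis gives h(v) ⊩ q′ ∨ e_{s−1}. If e_{s−1} is forced, then h(u) ⊩ q° by rigidity. So assume h(v) ⊩ q′. Let y ≥ h(u) force e_k ∧ src_k, and take a good h′ ≥ h with h′(u) = y.

If z ≥ h′(v) forces tgt_k, another use of (TL) gives a good map for S+src_k(u)+tgt_k(v) sending v to z. So z ⊩ p° by induction. Hence h′(v) forces the antecedent of (∗), and y ⊩ J_r by rigidity. Thus h(u) ⊩ e_k ∧ src_k → J_r, and the jump axiom applies.

**Suppose the program does not accept.** A *world* is a triple w = (s,S,F). Here s is a stratum, S is a store, and F is any set of pairs (q,u) with u ∈ S and q of stratum greater than s. The points of our model are the pairs (w,u) with u ∈ S. The atoms true at (w,u) are:

- the marks and the height symbol of u;
- the states q with (q,u) ∈ F;
- the states q of stratum s with S ⊢ q(u);
- the atoms e_i with i ≥ s;
- J_r, for r = (jump p; q′) with p of stratum k, if either s < k, or s = k and some v satisfies (q′,v) ∈ F and S+tgt_k(v) ⊢ p(v).

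Put w ≤ w′ if every node v of w is a node of w′ and every atom true at (w,v) is true at (w′,v). In that case put (w,u) ≤ (w′,u). Strata do not increase along ≤. By monotonicity of acceptance, (s,S,F) ≤ (s,S′,F) whenever S′ extends S.

The relation R connects only points of the same world. On the nodes of a world it is one of the following, with the same choice in every world:

- the reflexive transitive closure of the child relation (for IS4);
- its reflexive symmetric closure (for ITB);
- its transitive closure (for IGL);
- the universal relation, if d = 1 (for IS5).

Since R grows with the store, (F1) and (F2) hold. In the third case ⊏ decreases height, so we have an IGL model. In every case, the R-successors of height j of a node of height j+1 are exactly its children.

We check that Γ holds everywhere. The rigidity axioms are clear.

For (∗), only worlds (k,S,F) matter: in higher strata e_k is false, and in lower strata J_r is true. If the antecedent holds at v, then (q′,v) ∈ F. Inspecting the later world (k,S+tgt_k(v),F) gives S+tgt_k(v) ⊢ p(v). So J_r is true.

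Now consider an axiom e_s→α. In strata above s the atom e_s is false. In strata below s the atom e_{s−1} is true at all nodes, so the consequent of α is forced. This leaves the worlds (s,S,F), where q° holds at u exactly when S ⊢ q(u).

- For test, and and down, the antecedent of α is the condition in the rule.
- For mark and new, we obtain that condition by inspecting the later world with the enlarged store.
- For up, suppose S ⊢ q′(u). A later world has either lower stratum, in which case q° is true at all its nodes, or stratum s, in which case q is accepted at every child of u.
- For jump, let F′ = F ∪ {(q″,v) : q″ has stratum s and S ⊢ q″(v)} and w′ = (k,S+src_k(u),F′). This is a later world. In particular, any atom J true before has a test of stratum at least s > k, so it stays true. Since e_k ∧ src_k holds at (w′,u), the antecedent of α makes J_r true in w′. By the definitions of J_r and F′, this is exactly the condition in the jump rule.

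So Γ holds everywhere, and Φ fails at ((K,S₀,∅),ε). ∎

### 3.3 Counting to a tower

We describe programs in words. A program can walk to a node with a given mark, by moving up and down and then testing the mark.

Use marks 0, 1, min and max. A *digit* of a node is a child marked 0 or 1. A node x of height j is a *numeral*, with value val(x) < tow(j), if:

- x is marked min exactly when val(x) = 0, and max exactly when val(x) = tow(j)−1;
- for j > 0, the digits of x are numerals, there is exactly one digit of each value i < tow(j−1), and it carries exactly one of the marks 0 and 1, namely bit i of val(x).

Children that are not digits are ignored.

**Comparing numerals.** For c ∈ {−1,0,1} we define a state Add(j,c) of stratum j with the following property. Suppose that src_j and tgt_j occur exactly once each, at numerals x and y of height j respectively, and that no src_i or tgt_i with i < j occurs. Then Add(j,c) accepts, from any node, iff val(y) = val(x)+c.

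Add(0,c) accepts iff c = 0.

Add(j+1,c) walks to the digit of x marked min, holding the carry c in its state. At a digit u with bit β and carry γ, write β+γ = β′+2γ′ with β′ ∈ {0,1}. The program then does both of the following.

1. It jumps to the digit of y of value val(u) and tests for the mark β′.
2. It either checks that u is marked max and γ′ = 0, or jumps to the digit of x of value val(u)+1 and continues with carry γ′.

The test of each jump is a conjunction in stratum j. One conjunct checks that the target is a digit whose parent is marked tgt_{j+1} in (1), or src_{j+1} in (2). The other conjunct is Add(j,0) in (1) and Add(j,1) in (2). The induction hypothesis applies whenever the first conjunct holds. So the program performs binary addition, as required.

**Building numerals.** The procedure Build(j) runs in the top stratum, whose stores never contain src or tgt marks. It starts at a new node x of height j and returns to x.

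Build(0) marks x with min and max. Build(j+1) has three phases.

1. Any number of times, it creates a child, runs Build(j) there, and comes back.
2. It moves to a child marked min. It then repeatedly chooses a bit, marks the current child with it, and jumps to a sibling of the next value. It may stop only after marking a child that carries max.
3. It returns to x. It marks x with min if all the chosen bits were 0, and with max if all were 1. The state records this information.

The jump test is Add(j,1), conjoined with "up; down; test src_j".

In phase 2 all children of x are numerals, and exactly one child of each value is visited. So, by induction, whenever Build(j) returns, x is a numeral and nothing outside its subtree has changed. Every value below tow(j) can be produced. Each Build(j) is called from one place in Build(j+1), so no stack is needed.

**Simulating a machine.** The first N configurations of a deterministic one-tape machine form an N×N table over a finite alphabet. Entry (i+1,j) is a function f of the entries (i,j−1), (i,j) and (i,j+1), where positions outside the table count as #. We arrange that acceptance means that entry (N−1,0) is a fixed symbol acc.

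Every problem in TOWER reduces elementarily to this acceptance question, with an initially blank tape, N = tow(m) and m in unary. To see this, build the input into the machine.

Take d = K = m+2. A *cell* is a child of the root with two children, marked time and place, which are numerals of height m. Their values are the cell's coordinates. Two copies of Build(m) can construct a cell with any coordinates.

A test of stratum m+1 can check that the target of a jump is a cell whose coordinates differ from those of the source cell by given amounts in {−1,0,1}. It checks the target's height. It then jumps from each child of the source to the corresponding child of the target, using Add(m,c).

The main program creates any number of cells, moves to a cell (N−1,0), and enters the state Entry(acc). At a cell (i,j), the state Entry(δ) has two kinds of option.

- It checks that i = 0 and that δ is the initial symbol at place j. It can verify j = 0 by the mark min, and j > 0 by a jump to (i,j−1).
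- It chooses δ₋₁, δ₀, δ₁ with f(δ₋₁,δ₀,δ₁) = δ and δ₀ ≠ #. For each c it jumps to (i−1,j+c) in state Entry(δ_c). If δ₋₁ = #, it tests j = 0 in place of that jump. If δ₁ = #, it tests j = N−1.

By induction on i, Entry(δ) accepts only if δ is the correct entry. The converse holds when all N² cells exist. So the program accepts iff the machine does. Its size is polynomial in m and in the size of the machine. Lemma 2 now gives the first half of part (3) of the Theorem.

### 3.4 Height one

EXPSPACE equals alternating exponential time [2]. So from an instance of an EXPSPACE problem we can compute, in polynomial time, a number m in unary and a deterministic machine M with the following property. For N = 2^m, the instance is positive iff

∃b₀ ∀b₁ ∃b₂ ⋯ ∀b_{N−1}: M accepts the bit string b₀…b_{N−1} within N−1 steps.

The machine M simulates the alternating machine, reading its choices from an initial part of the string.

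Take d = K = 1. A cell is now a child of the root, with its two coordinates written in 2m marks chosen when it is created. A test of stratum 0 compares coordinates bit by bit, walking between source and target.

The program first creates any number of cells. It then visits cells (0,0), (0,1), …, (0,N−1) by jumps. It marks each with a bit, chosen existentially at even places and universally at odd places. Finally it runs Entry(acc) at a cell (N−1,0), as before. To read an input bit, it jumps to a cell with the same coordinates that carries such a mark.

This program has polynomial size and accepts iff the instance is positive. Lemma 2 completes the proof of part (3).

## 4. The transitive logics

We show that every non-theorem of IK4 has a countermodel made of trees of clusters of elementary depth. We work inside the canonical model (W,≤,R,V) of IK4.

### 4.1 Three relations

Being a prime theory is a closed condition on sets of formulas. So W is a compact metrizable subspace of Cantor space, and tp is continuous. The relations ≤ and R are closed. By compactness, so are compositions and projections of closed relations.

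Besides ⊏, we use two further relations:

- x ▷ y if xRy′ for some y′ ≥ y;
- x ⊴ y if x ⊏ y and y ▷ x.

From (F2) and (F1), respectively, we get:

- x ≤ x′ ⊏ y ≤ y′ implies x ⊏ y′;
- x′ ≥ x ▷ y ≥ y′ implies x′ ▷ y′.

Since R is transitive, it follows that ⊏, ▷ and ⊴ are transitive. All three are closed, and ⊏ and ▷ contain R. Also x ⊴ y ≤ y′ implies x ⊴ y′.

The *cluster* of a point x with xRx is {y : xRyRx}. Any two points of a cluster are related by ⊴. Write x ≼ y if x ≤ y or x ⊏ y. This is a preorder.

For a transitive relation ≺, call y ∈ X *≺-maximal in X* if y ≺ z ∈ X implies z ≺ y.

**Lemma 3.** Let X ⊆ W be closed, let ≺ be closed and transitive, and let x ∈ X. There is a ≺-maximal y in X with x = y or x ≺ y.

*Proof.* Consider the reflexive closure of ≺ on X. For a chain, the sets of upper bounds of its individual members are closed and have the finite intersection property. So every chain has an upper bound, and Zorn's lemma applies. ∎

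### 4.2 Lifting trees

In this section a *tree* is a finite rooted tree whose *vertices* are disjoint, nonempty, finite sets of *elements*. Each vertex is declared *plain* or *looped*, and plain vertices have one element.

For elements, put aRb if the vertex of a is a proper ancestor of the vertex of b, or if a and b lie in the same looped vertex. This relation is transitive. A *realisation* is an R-preserving map from the elements to W.

**Lemma 4 (lifting).** Choose a vertex f, the *focus*, and call the path from the root to f the *spine*. Let g map the elements to W. Suppose that:

1. For all a and b in a looped vertex v, we have g(a) R g(b) if v = f, g(a) ⊏ g(b) if v is another spine vertex, and g(a) ▷ g(b) if v is off the spine.
2. For each vertex v with parent u, there are a ∈ u and b ∈ v such that g(a) ⊏ g(b) if v is on the spine, and g(a) ▷ g(b) otherwise.

Then there is a realisation h ≥ g that agrees with g on f.

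*Proof.* Start with h = g on f, and move up the spine. Suppose h is defined on v, and u is its parent. With b as in (2), the point y = h(b) satisfies g(a) ⊏ y for every a ∈ u. If u = {a} is plain, choose h(a) ≥ g(a) with h(a) R y.

Suppose u = {a₁,…,a_k} is looped. By (1) we can choose an infinite chain

⋯ R z₃ R z₂ R z₁ R y, with z_{jk+i} ≥ g(a_i).

The tuples (z_{jk+1},…,z_{jk+k}) have a convergent subsequence. Let (h(a₁),…,h(a_k)) be its limit. Closedness gives h(a_i) ≥ g(a_i), and h(a_i) R z_l for every l. Hence h(a_i) R y. Taking a second limit gives h(a_i) R h(a_{i′}) for all i and i′.

Now treat the vertices off the spine, from the top down. If h is defined on the parent of v, some point y of its image satisfies y ▷ g(b) for all b ∈ v. Argue in the same way with a chain y R z₁ R z₂ R ⋯. Transitivity of R shows that h is a realisation. ∎

### 4.3 Patterns and rank

A *pattern* is a tree whose elements are labelled by types and which satisfies (Q2). We also require a plain root, at most n+1 vertices on each branch, at most n children at each vertex, and distinct labels within each vertex. The number π of patterns, up to isomorphism, is elementary in n.

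A realisation h of a pattern P is *exact* if tp(h(a)) is the label of a, for every a. Let W_P be the set of images of the root under exact realisations. This set is closed.

**Lemma 5.** Every point lies in some W_P.

*Proof.* Start with a plain root realised by the given point. Suppose that ◇A ∈ tp(h(a)) has no witness in the tree built so far. Choose an R-maximal y in {z : h(a) R z and z ⊩ A}, and give the vertex of a a new child. If yRy fails, the child is plain and is realised by y. Otherwise it is looped and is realised by y together with one point of each other type in the cluster of y.

Each A is used at most once among the children of a vertex. It is also used at most once on a branch. Indeed, suppose y was chosen for A, and let a lie at or below the vertex of y, with h(a) R z and z ⊩ A. Then yRz, so zRy by maximality. Hence h(a) and y lie in one cluster. The vertex of a is therefore looped and already contains an element of type tp(y), which is a witness.

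So the construction ends with a pattern. ∎

We say that a pattern P is:

- *alive* at x if x ⊏ y for some y ∈ W_P, and *dead* at x otherwise;
- *stable* at x if x ⊏ y and y ∈ W_P imply y ⊏ x.

Both deadness and stability are inherited along ≼. For stability, x ≼ x′ ⊏ y ∈ W_P gives y ⊏ x ≼ x′, and hence y ⊏ x′. Define the *rank*

ρ(x) = (number of patterns dead at x) + (number of patterns stable at x).

It is monotone along ≼ and at most 2π.

Under a realisation, all points of one vertex are ≼-equivalent. We can therefore speak of the rank of a vertex, and of a pattern being alive or stable at a vertex.

For a set τ of types, let X_τ be the set of reflexive points whose cluster contains a point of every type in τ. This set is closed.

### 4.4 Configurations

A *configuration* is a tree with a realisation h and the following additional structure.

**(C1) Core and pendants.** The *core* is a nonempty set of vertices closed under ancestors. Its elements are labelled by λ(a) = tp(h(a)). Each component of the remainder, called a *pendant*, is a copy of a pattern that is alive at the core vertex to which it is attached. Its elements keep their pattern labels, and they satisfy λ(a) ⊆ tp(h(a)).

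**(C2) Witnesses.** The labelled tree satisfies (Q2).

**(C3) Levels.** The core is partitioned into downward paths, called *segments*. The *level* ℓ(v) of a core vertex is the number of segments meeting the path from the root to v. We require

ℓ(v) ≤ (n+2)(ρ(v)+1).

**(C4) Brackets.** Each segment is parsed as one *block*. A block is either a single vertex, or a *bracket* enclosing one block or three consecutive blocks. Each bracket has a tag (τ,m), where m is ⊴-maximal in X_τ and m ⊴ h(a) for every element a inside the bracket. Nested brackets have different sets τ.

There are at most θ = 2^(2^n) sets of types, so a segment has at most 3^θ vertices. Hence every branch of every configuration has at most

**D = (n+2)(2π+1)·3^θ + n+1**

vertices. This bound is elementary in n.

Every configuration satisfies (Q1). Between core elements, this follows from the realisation. Within a pendant, it follows because a pattern that is alive somewhere has an exact realisation.

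It remains to consider aRb with a in the core and b in a pendant P. The ◇-condition follows from λ(b) ⊆ tp(h(b)). For the □-condition, P is alive at h(a). So h(a) ⊏ z for every point z of some exact realisation of P, and one of these points has type λ(b).

A *simulation* between labelled trees is a relation Z such that aZa′ implies:

- λ(a) ⊆ λ(a′);
- every R-successor of a is Z-related to an R-successor of a′;
- every R-predecessor of a is Z-related to an R-predecessor of a′.

Simulations are closed under union and composition. The graph of a map that preserves R and increases labels is a simulation.

**Proposition 6.** For every demand at an element a of a configuration, there is a simulation into a configuration that relates a to an element where the demand fails locally.

### 4.5 Proof of Proposition 6

We use four operations. Each applies Lemma 4 to a map g, which equals h unless stated otherwise.

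Replacing points by ≤-larger points does not decrease ranks or core labels. It also preserves the conditions λ(a) ⊆ tp(h(a)) and m ⊴ h(a). So (C3) and (C4) need checking only at new or altered vertices. An operation may, however, kill pendants or violate (C2). We therefore follow each operation by a repair.

**Repair.** All four operations have the following property. A pendant formerly attached to v is afterwards attached to a vertex v′ of the same level, and the old points of v are ≼ the new points of v′.

Suppose the pendant's pattern is now dead at v′. It was alive at v, so the new rank of v′ exceeds the old rank of v. Move the pendant into the core, making each of its vertices a separate segment. These vertices have rank at least ρ(v′) and level at most

ℓ(v)+n+1 ≤ (n+2)ρ(v′)+n+1.

So (C3) holds for them. Do this for all dead pendants.

Then, for each core element a and each ◇A ∈ λ(a), choose y with h(a) R y and y ⊩ A. By Lemma 5, attach to the vertex of a an exactly realised pendant with root y. Its pattern is alive there.

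The result is a configuration. Repair does not change the labels of existing core elements, and the inclusion of the old tree is a simulation.

**Operation 1: refuting an implication at a plain core vertex {a}.** Choose y ≥ h(a) that forces the antecedent but not the consequent. Put g(a) = y and lift with focus {a}. The identity is a simulation, and the implication now fails locally at a.

**Operation 2: creating a pattern P that is alive at a core vertex v.** By Lemma 3, choose a ⊏-maximal y in W_P such that the points of v are ⊏ y. Then P is stable at y. We add a plain vertex f, realised by y, at a position determined as follows.

*Case 1: P is not stable at v.* Attach f to v. Since ρ(y) > ρ(v), we have ℓ(v) ≤ (n+2)ρ(y).

*Case 2: P is stable at v.* Let u be the highest vertex, on the path from the root to v, at which P is stable. Every point z realising an element on the path from u to v satisfies z ⊏ y. By stability it also satisfies y ⊏ z. So all these points are pairwise related by ⊏.

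Make u looped. For each element b on this path strictly below u, add to u a copy b\* with g(b\*) = h(b). Keep all the old vertices, and attach f to u.

If u has a parent, then P is not stable there, so the parent's rank is less than ρ(y). Hence ℓ(u) ≤ (n+2)ρ(y)+1. This inequality also holds if u is the root.

In both cases, lift with focus f. Then complete f to an exactly realised copy of P. Put this copy in the core, with each vertex a separate segment. Its vertices have rank at least ρ(y) and level at most (n+2)ρ(y)+1+(n+1), so (C3) holds. In Case 2, the new points of u lie in one cluster with its lifted old points, so (C4) holds by transitivity of ⊴.

Let Z consist of the identity on old elements and, in Case 2, the pairs (b,b\*). This is a simulation. Indeed, b\* sees every old successor of b. Every predecessor of b either sees b\* itself or has a copy that does.

Under Z, every element at or above v is related to an element that sees the whole new copy of P. Consequently, if a pendant copy of P was attached to v, we may also relate its elements to the corresponding elements of the new core copy. The enlarged relation is still a simulation.

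**Operation 3: bracketing a looped core vertex v.** Let τ be the set of labels in v, and suppose that no bracket enclosing v has a tag with this τ. Take a point x realising an element of v. Then x ∈ X_τ and x ⊴ x. By Lemma 3, there is a ⊴-maximal m in X_τ with x ⊴ m.

Let g send each element of v to a point of the same type in the cluster of m. Then x ⊴ g(b) for all b ∈ v. The relation x ⊏ g(b) gives the lifting condition for the parent of v. The relation g(b) ▷ x gives it for the children.

Lift with focus v, and enclose v in a bracket with tag (τ,m). The outer tags remain valid by transitivity of ⊴, and the rank of v has not decreased. The labels in v are unchanged, and the identity is a simulation.

**Operation 4: refuting an implication at an element a of a looped core vertex v.** Let τ be the set of labels in v. After Operation 3, if necessary, v lies in a bracket β with a tag (τ,m).

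Put x = h(a). We have m ⊴ x and x ∈ X_τ, so maximality gives x ⊴ m. Therefore

x ⊏ h(b) and h(b) ▷ x, for every element b inside β.

Call an element of β *upper* if it lies at or above v, and *lower* if it lies at or below v. The elements of v are both. For upper b and c we have h(b) R x ⊏ h(c), so h(b) ⊏ h(c). For lower b and c we have h(b) ▷ x R h(c), so h(b) ▷ h(c).

Replace the whole content of β by three consecutive vertices:

- a looped vertex v⁻ containing a copy b⁻ of each upper element b, with g(b⁻) = h(b);
- a plain vertex f, realised by a point y ≥ x that forces the antecedent but not the consequent;
- a looped vertex v⁺ containing a copy b⁺ of each lower element b, with g(b⁺) = h(b).

Subtrees attached to vertices of β strictly above v are reattached to v⁻. All other subtrees attached to β, including any continuation of the segment, are reattached to v⁺.

Lemma 4 applies with focus f. We verified condition (1) above. For condition (2), use g(a⁻) ⊏ y and y ▷ g(a⁺). For the other edges, use the copies of their old endpoints.

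Levels are unchanged. Each new point is ≥ an old point of β, so (C3) and (C4) hold.

Let Z relate each element outside β to itself, each element of β to its copies, and a also to the element of f. To match a successor c, use c⁺ if it exists, and otherwise the only partner of c. To match a predecessor c, use c⁻ if it exists, and otherwise the only partner of c. These choices work for three reasons:

- v⁻ sees all three new vertices and all the reattached subtrees;
- all three new vertices see v⁺ and the subtrees attached to it;
- the relation between elements outside β is unchanged.

So Z is a simulation, and the implication fails locally at f.

**Meeting a demand.** If a lies in a pendant P, first apply Operation 2 to P at the vertex where it is attached. This relates a to a core element with the same label. So we may assume that a is in the core.

For an implication, use Operation 1 or Operation 4.

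For a demand □A, choose z with h(a) ⊏ z and z ⊮ A. By Lemma 5, z ∈ W_P for some P. Then P is alive at the vertex of a, and its root label omits A. Operation 2 relates a to an element that sees the root of the new copy of P, so □A fails locally there. ∎

### 4.6 Finite countermodels

Suppose φ ∉ IK4. Take a single plain core vertex realised by a point that refutes φ, and repair it. This gives a configuration with a label that omits φ.

To *prune* a labelled tree, repeatedly delete one of two equally labelled elements of a vertex, or one of two isomorphic sibling subtrees. The original tree retracts onto the pruned tree by a map that preserves R and labels. So pruning preserves (Q1) and (Q2), and both the inclusion and the retraction are simulations.

Let c_i be the number of pruned trees with at most i vertices on each branch. Then

c_{i+1} ≤ 2^(2^n+1) · 2^(c_i).

Take the disjoint union of the pruned labelled trees of all configurations, with one tree from each isomorphism class. It has at most tow(D+O(n)) elements.

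Let ≤ be the union of all simulations between these trees. It is a preorder satisfying (F1) and (F2), and Proposition 6 gives (Q3). By Lemma 1, we have a transitive countermodel to φ. This proves part (4) of the Theorem for IK4.

**IS4.** Obtain φ′ from φ by recursively replacing □A with A∧□A and ◇A with A∨◇A. The reflexive closure of a transitive model is again a model. In it, φ holds exactly where φ′ held before. Hence φ ∈ IS4 iff φ′ ∈ IK4, and countermodels transfer with the same size. The length of φ′ is at most exponential in that of φ.

**ID4.** In a transitive model, the points that force ◇⊤∧□◇⊤ form a serial submodel closed under ≤ and R. Hence φ ∈ ID4 iff (◇⊤∧□◇⊤)→φ ∈ IK4, and the size bound transfers again.

**IGL.** Run the construction in any IGL countermodel instead of the canonical model. Topology was used only for maximal points and for lifting looped vertices. Maximal points for R and ⊏ now exist by well-foundedness.

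Looped vertices never arise: there are no reflexive points, and Case 2 of Operation 2 would give y ⊏ y. In the resulting finite model, the number of proper ancestors does not decrease along ≤ and strictly increases along R. So there is no infinite ⊏-chain, and we have an IGL countermodel of the required size.

## 5. The other modal upper bounds

### 5.1 IK, ID, IT, IKB, IDB and ITB

Here the usual bounded-depth argument suffices (compare [19]). Fix a countermodel to φ in the appropriate class, and let d be the modal depth of φ.

Consider ordinary finite trees of depth at most d, with a map h into the countermodel that sends parent–child pairs into R. Label them by tp∘h. Call such a tree *full* if every node of depth less than d has children witnessing all the ◇-formulas in its label and, in the serial case, has at least one child. Every such tree extends to a full one.

On the union of the full trees, let R be the child relation, closed under reflexivity and symmetry as the logic requires. In the serial case, add loops at depth d. Put a ≤ a′ if some map between their trees preserves roots and parents, increases labels, and sends a to a′.

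Then (F1) and (F2) hold, and (Q1) and (Q2) hold at nodes of depth less than d. Implication demands are met by applying (TL) and extending to a full tree. The same works for □-demands at depth less than d, after adding a refuting child.

The order ≤ preserves depth, and R increases it by at most one. So the induction of Lemma 1 works at depth i for formulas of modal depth at most d−i. In particular, φ fails at a root.

Pruning isomorphic sibling subtrees leaves a countermodel of size tow(O(n)). This completes part (4). Enumerating all models up to the bound in (4) shows that the ten modal logics in part (1) are in TOWER.

### 5.2 The Euclidean logics

Let L be one of the six Euclidean logics. A *profile* F is a set of pairs (i,t), where i ∈ {0,1,2} is the *sort* and t is a type, with exactly one pair of sort 0. The label of (i,t) is t.

Let R_F be the least relation that contains all pairs from sort 0 to sort 1 and from sort 1 to sort 2, and that has whichever of reflexivity, symmetry, transitivity and the Euclidean property L requires. Call F *coherent* if it satisfies (Q1) and (Q2), and R_F is serial when L requires this. Put

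↓F = {(i,s) : s ⊆ t for some (i,t) ∈ F}.

For a point x of an L-model, put

F_x = {(i,tp(y)) : i ≤ 2 and y ∈ R^i(x)}.

The Euclidean property gives R(x)×R²(x) ⊆ R and R³(x) ⊆ R²(x). By the first inclusion, any choice of representatives maps R_{F_x} into R, which gives (Q1). Any two elements of sort 2 are related, since an element of sort 1 sees both. Together with the second inclusion, this gives (Q2) and, where required, seriality. So F_x is coherent.

Consider the following game. Builder starts with a coherent profile whose label of sort 0 omits φ. Given the current profile F, Challenger picks a demand A at some (i,t) ∈ F and issues the *query* (↓F,i,t,A). Builder must answer with a coherent F′ such that ↓F ⊆ ↓F′ and A fails locally at some (i,t′) ∈ F′ with t ⊆ t′. Builder loses only when unable to move.

If φ ∉ L, Builder wins by always playing profiles F_x from a countermodel. A demand at y ∈ R^i(x) fails locally at some y′ ≥ y. By (F2), y′ ∈ R^i(x′) for some x′ ≥ x. By (F1), ↓F_x ⊆ ↓F_{x′}. So F_{x′} is a valid answer.

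Conversely, take the disjoint union of the profiles reachable under a winning strategy. Put a ≤ a′ if some map between their profiles preserves sorts, increases labels, and sends a to a′. Such maps preserve the relations R_F, so (F1) and (F2) hold. Builder's answers give (Q3). By Lemma 1, this is an L-countermodel to φ.

Along a play, ↓F strictly increases at most 3·2^n times. For a fixed ↓F there are at most 3n·2^n queries. So some query repeats within 2^O(n) rounds. If Builder can survive until the first repetition, then Builder wins, by resuming the strategy from the earlier occurrence whenever a query repeats.

Each move can be written and checked in time 2^O(n). So the game is decidable in alternating exponential time, which is EXPSPACE. Together with part (3), this proves part (2).

## 6. Intuitionistic conditional logic

IntCK [14, 3] has a *would* conditional A □→ B and a *might* conditional A ◇→ B. Write them as □_A B and ◇_A B. Over intuitionistic logic, IntCK has the following axioms, for each antecedent A:

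- □_A(B∧C) ↔ □_A B ∧ □_A C, and □_A ⊤;
- ◇_A(B∨C) ↔ ◇_A B ∨ ◇_A C, and ¬◇_A ⊥;
- ◇_A B ∧ □_A C → ◇_A(B∧C);
- (◇_A B → □_A C) → □_A(B→C).

Its rules allow replacement of provable equivalents in antecedents and in consequents. For a fixed A, the axioms are theorems of IK. Conversely, the IK axioms and necessitation are derivable for □_A and ◇_A [14, 3].

Let IK_ω be the logic with countably many pairs of IK modalities. The canonical model argument treats each pair separately. So IK_ω is complete for models with one relation for each pair, each satisfying (F1) and (F2). In particular, it is conservative over IK. The argument of Section 5.1, with edges labelled by modalities, puts IK_ω in TOWER.

Index the modalities by the classes [A] of IntCK-equivalent formulas. Define a translation ♭ that commutes with the propositional connectives and satisfies

(□_A B)♭ = □_{[A]} B♭ and (◇_A B)♭ = ◇_{[A]} B♭.

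**Lemma 7.** χ ∈ IntCK iff χ♭ ∈ IK_ω.

*Proof.* Translate an IntCK derivation. The axioms become theorems. Replacement in consequents is admissible in IK_ω. The conclusion of a replacement in an antecedent becomes a formula C↔C.

Conversely, choose a representative of each class and read its modalities as conditionals with that antecedent. This turns an IK_ω derivation into an IntCK derivation. By the replacement rules, the formula obtained from χ♭ is provably equivalent to χ. ∎

To compute χ♭, up to renaming indices, we need to know which antecedents in χ are equivalent. Decide these equivalences in order of increasing conditional depth. By Lemma 7, deciding A↔B takes one query to IK_ω, once the equivalences between antecedents inside A and B are known. Thus O(|χ|²) queries, each of size polynomial in |χ|, decide χ. So IntCK is in TOWER.

Finally, Lemma 7 shows that reading □ and ◇ as □_⊤ and ◇_⊤ reduces IK to IntCK. So IntCK is TOWER-hard. This completes the proof of the Theorem. ∎
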